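\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Global well-posedness of the defocusing cubic Schr\"odinger equation in two and three dimensions with data growing sublinearly at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

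\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on $\R^2$ and $\R^3$ with initial data that may be unbounded at infinity. We prove global existence, uniqueness and continuous dependence when the initial amplitude is a symbol of any order $\beta<1$. Subquadratic phases and potentials are allowed, and there is no smallness, symmetry or non-vanishing condition. The range of $\beta$ is optimal. The datum $\jx^\beta$ has no global radial solution if $\beta=1$, and no local radial solution if $\beta>1$.
\end{abstract}

\section{Introduction}
This paper concerns solutions, possibly unbounded in $x$, of the Cauchy problem
\begin{equation}\label{NLS}
i\partial_tu=-\tfrac12\Delta u+V(x)u+|u|^2u,\quad (t,x)\in\R\times\R^d;\qquad u|_{t=0}=u_0,
\end{equation}
where $d=2$ or $3$. Put $\jx=(1+|x|^2)^{1/2}$ and fix $0<\rho\le1$. For $m\in\R$, let $S^m$ be the Fr\'echet space of smooth functions with
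$$
|\partial_x^\alpha f(x)|\le C_\alpha\jx^{m-\rho|\alpha|}\quad\text{for all }\alpha .
$$
For a compact interval $I$ we put $S^m(I)=C^\infty(I;S^m)$ and $\Sch(I)=C^\infty(I;\Sch)$, where $\Sch$ is the Schwartz space. Our hypothesis on the data is the following.

\begin{assumption}\label{A}
For some $0\le\beta<\rho$ we have $u_0=e^{i\varphi_0}a_0$ with $a_0\in S^\beta$, and $\varphi_0,V\in S^{2\beta}$ are real-valued.
\end{assumption}

The main case is $\rho=1$. It contains the data $\jx^\beta$ and $(x_1+ix_2)\jx^{\beta-1}$ for every $\beta<1$, as well as their perturbations by arbitrarily large Schwartz functions. It also contains a condensate at rest in a uniform gravitational field, for which $V=x_d$ and $|u_0|^2\sim|x_d|$ as $x_d\to-\infty$, provided the density is regularized so that $a_0\in S^{1/2}$.

For $V=0$ and $u_0\in H^1$, the global theory of \eqref{NLS} is classical (see \cite{Cazenave}). It has been extended to data whose modulus tends to a constant and whose renormalized energy is finite by Zhidkov \cite{Zhidkov}, B\'ethuel--Saut \cite{BS}, G\'erard \cite{Gerard}, Gallo \cite{Gallo} and Antonelli--Hientzsch--Marcati \cite{AHM}. Alazard--Carles \cite{AC} constructed local solutions with bounded amplitudes and quadratic phases and potentials. More is known on the line. Dodson--Soffer--Spencer \cite{DSS} studied bounded data there. Kotani--Wang--Xu--Zhang \cite{KWXZ} and Klaus \cite{Klaus} recently obtained global solutions of the one-dimensional, completely integrable equation for large classes of non-decaying data. Bourgain \cite{Bourgain} and Bringmann--Staffilani \cite{BrSt} treated samples of Gibbs measures on $\R$, which grow like a power of $\log|x|$.

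Data with power-like growth have a long history for the Korteweg--de Vries equation. Menikoff \cite{Menikoff} and Bondareva--Shubin \cite{BoSh,Bondareva} solved it globally for symbols of sublinear growth; see also Kenig--Ponce--Vega \cite{KPV}. Kappeler--Perry--Shubin--Topalov \cite{KPST} proved the corresponding theorem for the defocusing modified KdV equation, for all orders below $1/2$. For the cubic Schr\"odinger equation on the line, Gonzalez \cite{Gonzalez} studied solutions with asymptotic expansions in powers of $x$. Such an expansion cannot begin with a positive power, because nothing would balance $|u|^2u$. As far as we know, no analogue of the KdV theorems was available for \eqref{NLS} with $d\ge2$, for any $\beta>0$.

We prove this analogue in the optimal range of $\beta$. Uniqueness will hold in the class $\X(I)$ of all $u\in C^\infty(I\times\R^d)$ for which there is $\gamma<1$ such that
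\begin{equation}\label{class}
|\partial_x^\alpha u(t,x)|\le C_\alpha\jx^{\gamma(1+|\alpha|)}\quad\text{on }I\times\R^d,\text{ for all }\alpha .
\end{equation}
In other words, the amplitude and the local frequency grow sublinearly. We fix a radial function $\chi\in C_0^\infty(\R^d)$ with $0\le\chi\le1$, $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$.

\begin{theorem}\label{main}
Let $d=2$ or $3$.

\emph{(i)} Under Assumption \ref{A}, the problem \eqref{NLS} has a solution $u\in C^\infty(\R\times\R^d)$ such that, on every interval $I=[-T,T]$,
$$
u=e^{i\varphi}b\quad\text{with }b\in S^\beta(I)\text{ and real }\varphi\in S^{2\beta}(I).
$$
It belongs to $\X(I)$ and is the only solution in $\X(I)$. If a sequence of triples $(a_0,\varphi_0,V)$ is bounded in $S^\beta\times S^{2\beta}\times S^{2\beta}$ and converges in $C^\infty_{\rm loc}(\R^d)$, then the solutions converge in $C^\infty_{\rm loc}(\R\times\R^d)$ to the solution associated with the limit.

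\emph{(ii)} Let $V=0$ and $u_0=\jx^\beta$. There is an absolute constant $T_0$ with the following property. If $\beta=1$ and $T\ge T_0$, or if $\beta>1$ and $T>0$, then \eqref{NLS} has no smooth radial solution on $[0,T]\times\R^d$, whatever its growth. Moreover, for large $n$ the finite energy solutions $u_n$ with data $\chi(x/n)u_0$ satisfy
$$
\sup_{0\le t\le T}\int_{|x|\le1}\big(|\nabla u_n|^2+|u_n|^4\big)\,dx\ge n^2 .
$$
\end{theorem}

\begin{remark}
The solutions with truncated data $\chi(x/n)\jx^\beta$ therefore converge in $C^\infty_{\rm loc}(\R\times\R^d)$ if and only if $\beta<1$. Part (ii) also rules out global well-posedness for $\beta\ge1$ in every $O(d)$-invariant class, since uniqueness forces the solution to be radial. Blow-up at $\beta=1$ can be seen explicitly. The function $\ell^{-3/2}x_1e^{i\ell'x_1^2/(2\ell)}$ solves \eqref{NLS} with $V=0$ when $\ell''=-2\ell^{-2}$, and the solution with $\ell(0)=1$, $\ell'(0)=0$ reaches zero at $t=\pi/4$. The symbol estimates in Assumption \ref{A} are essential to our argument, and we make no claim about arbitrary bounded smooth data.
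\end{remark}

Let us describe the proof. In Section \ref{reduction} we follow the scheme of Bondareva--Shubin. We solve the equation modulo $\Sch$ and look for a correction $z$ in $\Sch$. The approximate solution has the form $e^{i\varphi}a$ and is obtained from Grenier's system \cite{Grenier}. The equation for $z$ contains the term $a^2\bar z$, which is unbounded and does not preserve the $L^2$ norm. In Section \ref{energy} we use a modulated energy, in the spirit of Brenier \cite{Brenier} and Lin--Zhang \cite{LinZhang}, to bound $\nabla z$ and $|a+z|^2-|a|^2$ in $L^2$.

This bound does not by itself prevent a loss of regularity or decay. High frequencies travel far, and far away the coupling is strong and may generate still higher frequencies. To exclude this for every $\beta<1$, we must show that the evolution at frequency $N$ is perturbative as soon as $|a|\le N^{1-\varepsilon}$. We do so in Section \ref{high}. We cut off the coefficients at a radius depending on $N$, a device used for linear equations with growing potentials by Yajima--Zhang \cite{YZ} and Mizutani \cite{Mizutani}. We then remove the term in $\bar z$ by a Bogoliubov transformation (compare \cite{GNT} for a constant background), whose symbol depends on the low frequencies of the solution itself. The remaining rough coefficients are bounded in $L^2+L^\infty$ uniformly in $N$, and such potentials are subcritical for $d\le3$. Sections \ref{proof1} and \ref{proof2} contain the proofs of the two parts of Theorem \ref{main}. The linear estimate needed in Section \ref{high} is proved in Appendix \ref{app}.

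We write $X\lesssim Y$ for $X\le CY$, and $\norm{\cdot}_r$ for the norm of $L^r(\R^d)$. We put $D_x=-i\nabla$ and denote by $h^w$ the Weyl quantization of $h(x,\xi)$. For dyadic $N$ we put $P_{\le N}=\chi(D_x/N)$ and $P_N=P_{\le N}-P_{\le N/2}$. Finally, $p=8/d$, so that $(p,4)$ is a Strichartz pair.

\section{Reduction to a priori estimates}\label{reduction}
For a real phase $\varphi$, put
$$
v=\nabla\varphi,\qquad \D=\partial_t+v\cdot\nabla+\tfrac12\dv v .
$$
Then $u=e^{i\varphi}b$ solves the equation in \eqref{NLS} if and only if
\begin{equation}\label{beq}
i\D b=-\tfrac12\Delta b+\big(\partial_t\varphi+\tfrac12|v|^2+V+|b|^2\big)b .
\end{equation}
We call $(a,\varphi)\in S^\beta(I)\times S^{2\beta}(I)$, with $\varphi$ real, a \emph{background} if both
$$
\theta:=\partial_t\varphi+\tfrac12|v|^2+V+|a|^2\quad\text{and}\quad r:=-i\D a-\tfrac12\Delta a+\theta a
$$
belong to $\Sch(I)$. Writing $b=a+z$, we can then put \eqref{beq} in the form
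\begin{equation}\label{zeq}
i\D z=-\tfrac12\Delta z+q\,(a+z)+\theta z+r,\qquad q:=|a+z|^2-|a|^2 .
\end{equation}
Since $\rho>\beta$, every background satisfies
\begin{equation}\label{bg}
|a|+|v|\lesssim\jx^\beta,\qquad |\nabla a|+|\nabla v|\lesssim1,\qquad |\D a|+|\nabla^2v|\lesssim\jx^{-\beta}.
\end{equation}

\begin{lemma}\label{formal}
Under Assumption \ref{A}, there is a background on $I=[-T,T]$ equal to $(a_0,\varphi_0)$ at $t=0$. If $(a_0,\varphi_0,V)$ ranges over a bounded set, then $(a,\varphi,\theta,r)$ can be chosen in a bounded set. If $a_0,\varphi_0,V$ have compact support, then so do $a$ and $\varphi$.
\end{lemma}

\begin{proof}
Starting from $(a_0,\varphi_0)$, define
\begin{align*}
a_{j+1}&=a_0-\int_0^t\Big(\nabla\varphi_j\cdot\nabla a_j+\tfrac12a_j\Delta\varphi_j-\tfrac i2\Delta a_j\Big)ds,\\
\varphi_{j+1}&=\varphi_0-\int_0^t\Big(\tfrac12|\nabla\varphi_j|^2+V+|a_{j+1}|^2\Big)ds .
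\end{align*}
Let $\kappa=2(\rho-\beta)>0$. By induction, $a_j\in S^\beta(I)$, $\varphi_j\in S^{2\beta}(I)$ and
$$
a_{j+1}-a_j\in S^{\beta-j\kappa}(I),\qquad \varphi_{j+1}-\varphi_j\in S^{2\beta-j\kappa}(I).
$$
Indeed, each term containing derivatives gains at least $\kappa$ over the previous step. The term $|a_{j+1}|^2-|a_j|^2$ is handled by the first inclusion at the current step.

Now take the asymptotic sum
$$
a=a_0+\sum_{j\ge0}\big(1-\chi(x/R_j)\big)(a_{j+1}-a_j),
$$
and define $\varphi$ in the same way. If $R_j\to\infty$ fast enough, then $a-a_j\in S^{\beta-j\kappa}(I)$ and $\varphi-\varphi_j\in S^{2\beta-j\kappa}(I)$ for every $j$. The choice of $R_j$ depends only on bounds for the seminorms of the data. Consequently $\theta$ and $\D a-\frac i2\Delta a$ lie in $S^{2\beta-j\kappa}(I)$ for every $j$, hence in $\Sch(I)$. The construction preserves the initial values and does not enlarge the union of the supports.
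\end{proof}

Existence will follow by compactness from the next estimate.

\begin{proposition}\label{apriori}
Let $(a,\varphi)$ be a background on $[0,T]$ and let $0<T'\le T$. Suppose that $z\in\Sch([0,T'])$ solves \eqref{zeq} with $z(0)=0$. Then each Schwartz seminorm of $z(t)$ is bounded on $[0,T']$ by a constant depending only on $T$, $\beta$, $\rho$ and bounds for the seminorms of $a,\varphi,\theta,r$.
\end{proposition}

Until this proposition is proved, all constants may depend on these quantities, but not on $z$ or $T'$.

\section{Modulated energy}\label{energy}
We use the density
$$
e=|\nabla z|^2+q^2+\jx^{-2\beta}|z|^2 .
$$

\begin{lemma}\label{local}
For every smooth solution $z$ of \eqref{zeq} there is a smooth vector field $\mathbf j$ such that
\begin{align}
|\partial_te+\dv\mathbf j|&\lesssim e+\jx^2|r|^2+|\nabla r|^2,\label{law}\\
|\mathbf j|&\lesssim\jx^\beta e+|\nabla z||\Delta z|+|q||z||\nabla z| .\label{flux}
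\end{align}
\end{lemma}

\begin{proof}
Let $b=a+z$ and $\D_0=\partial_t+v\cdot\nabla$. Equation \eqref{zeq} reads
$$
\D_0z=\tfrac i2\Delta z-iqb-(\tfrac12\dv v+i\theta)z-ir .
$$
Differentiating it and using \eqref{bg}, we obtain
\begin{equation}\label{e1}
\D_0|\nabla z|^2=\dv\re\big((i\Delta z-2iqb)\nabla\bar z\big)+2q\im(\bar b\Delta z)+O(e+|\nabla r|^2).
\end{equation}
Since $q=|z|^2+2\re(\bar az)$ and $\im(\bar bz)=\im(\bar az)$, we have
\begin{align*}
(\D_0+\dv v)q&=2\re(\bar b\,\D z)+2\re(\bar z\,\D a)\\
&=-\im(\bar b\Delta z)+O\big(\jx^{-\beta}|z|+\jx|r|\big).
\end{align*}
Therefore
\begin{equation}\label{e2}
\D_0q^2=-2q\im(\bar b\Delta z)+O(e+\jx^2|r|^2).
\end{equation}
Finally,
$$
\D_0|z|^2=-\dv\im(\bar z\nabla z)+2q\im(\bar za)+O(|z|^2+|r|^2).
$$
As $|a|+|v|\lesssim\jx^\beta\le\jx$, this gives
\begin{equation}\label{e3}
\D_0(\jx^{-2\beta}|z|^2)=-\dv\big(\jx^{-2\beta}\im(\bar z\nabla z)\big)+O(e+|r|^2).
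\end{equation}
Add \eqref{e1}--\eqref{e3}. The terms $\pm2q\im(\bar b\Delta z)$ cancel, and the lemma follows with
\[
\mathbf j=ve-\re\big((i\Delta z-2iqb)\nabla\bar z\big)+\jx^{-2\beta}\im(\bar z\nabla z).\qedhere
\]
\end{proof}

In the rest of this section and in Section \ref{high}, $z$ is as in Proposition \ref{apriori}. For integers $m\ge0$ put $E_m(t)=\int\jx^{2m}e\,dx$.

\begin{lemma}\label{weighted}
We have $E_0\lesssim1$. For $m\ge1$ we have
\begin{equation}\label{Em}
E_m'\le C_m\big(1+E_m+\norm{\nabla z}_{H^m}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{law} and Gronwall's lemma. For the second we must bound $\int\jx^{2m-1}|\mathbf j|\,dx$. Note that $|z|\le2|a|+|q|^{1/2}$. By \eqref{flux} and H\"older's inequality, the integral is at most a constant times
$$
E_m+E_m^{1/2}\Big(\norm{\jx^{m-1}\Delta z}_2+\norm{q}_2^{1/2}\norm{\jx^{m-1}\nabla z}_4\Big).
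$$
Now use $\norm{q}_2\lesssim1$, the embedding $H^1\subset L^4$, and the standard interpolation inequality
$$
\norm{\jx^{m-1}f}_{H^1}\le C_m\big(\norm{\jx^mf}_2+\norm{f}_{H^m}\big)
$$
with $f=\nabla z$.
\end{proof}

\section{High-frequency estimates}\label{high}
Since $\beta<1$, we can fix $\delta>0$ and $\nu\in[3/4,1)$ with $\beta(1+\delta)\le\nu$. For dyadic $N\ge2$ put
$$
L=N^{1+\delta},\qquad A=N^\nu .
$$
Thus $\jx^\beta\lesssim A$ for $|x|\le2L$, while $A/N\to0$ and $N/L\to0$. For an interval $J=[t_0,t_1]\subset[0,T']$ with $|J|\le1$, define
\begin{align*}
s_N(J)&=\norm{P_Nz}_{L^\infty(J;L^2)}+\norm{P_Nz}_{L^p(J;L^4)},\\
\eta_N(J)&=\sup_{t\in J}\norm{\jx^2z(t)}_{H^1(|x|>L)} .
\end{align*}
Bernstein's inequality and $E_0\lesssim1$ give $s_N(J)\lesssim1$. The aim of this section is the following estimate, which is linear in $z$.

\begin{proposition}\label{key}
There are $N_0\ge128$ and $\tau_0\in(0,1]$ such that, for $N\ge N_0$, $|J|\le\tau_0$ and every $k$,
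$$
s_N(J)\le C\norm{P_Nz(t_0)}_2+C|J|^{1/4}\sum_{N'>N/64}s_{N'}(J)+C\eta_N(J)+C_kN^{-k}.
$$
\end{proposition}

The proof uses a Strichartz estimate, which is established in Appendix \ref{app}.

\begin{proposition}\label{strichartz}
Let $h(t,x,\xi)$ be real, smooth and compactly supported in $x$, with
\begin{equation}\label{hbound}
|\partial_x^\alpha\partial_\xi^\mu h|\le C_{\alpha\mu}A^{\max(2-|\alpha|,0)}N^{-|\mu|}\quad\text{on }J\times\R^{2d}.
\end{equation}
There are $\tau_0\in(0,1]$ and $C$, depending only on the constants $C_{\alpha\mu}$, such that the following holds. If $1\le A\le\tau_0N$, $|J|\le\tau_0$ and $i\partial_tY=(-\frac12\Delta+h^w)Y+F$, then
$$
\norm{Y}_{L^\infty(J;L^2)\cap L^p(J;L^4)}\le C\norm{Y(t_0)}_2+C\norm{F}_{L^1(J;L^2)+L^{p'}(J;L^{4/3})}.
$$
\end{proposition}

\begin{proof}[Proof of Proposition \ref{key}]
Because $s_N(J)\lesssim1$, we may assume that $\eta:=\eta_N(J)\le1$.

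\medskip\noindent\textbf{Truncation of the coefficients.}
Put $a_L=\chi(x/L)a$, $\varphi_L=\chi(x/L)\varphi$ and $v_L=\nabla\varphi_L$, and let $\D_L$ be the operator $\D$ associated with $\varphi_L$. The functions $a_L$ and $v_L$ are bounded in $S^\beta(I)$, and $\varphi_L$ is bounded in $S^{2\beta}(I)$, uniformly in $L$. In particular
$$
|a_L|+|\partial_ta_L|+|v_L|\lesssim A,
$$
and all spatial derivatives of $a_L$ and $v_L$ of positive order are uniformly bounded. Put
$$
W=|a_L|^2,\qquad G(b)=(|b|^2-W)b,\qquad q_L=|a_L+z|^2-W .
$$
Then
\begin{equation}\label{trunc}
i\D_Lz=-\tfrac12\Delta z+G(a_L+z)+\theta z+r+g,
\end{equation}
where $g=i(\D_L-\D)z+q(a+z)-q_L(a_L+z)$ vanishes for $|x|\le L$. The terms $|z|^2z$ cancel in $g$, so
$$
|g|\lesssim\jx^2|z|+\jx|\nabla z|+\jx|z|^2 .
$$
Similarly, $q_L-q$ vanishes for $|x|\le L$ and is $O(\jx|z|)$. Sobolev's inequality and $E_0\lesssim1$ now give
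\begin{equation}\label{basic}
\norm{g}_2\lesssim\eta,\qquad\norm{\nabla z}_2+\norm{q_L}_2\lesssim1,\qquad\norm{z}_2\lesssim A .
\end{equation}

Split off the low frequencies by setting
$$
z^\flat=P_{\le N/64}z,\qquad\zeta=z-z^\flat,\qquad B=a_L+z^\flat .
$$
Bernstein's inequality gives $\norm{\zeta}_2\lesssim N^{-1}$ and $\norm{\zeta}_4\lesssim1$. We claim that
\begin{equation}\label{Bbounds}
\begin{gathered}
\norm{B}_\infty\lesssim A,\qquad\norm{\nabla B}_\infty\lesssim N^2,\qquad\norm{\,|B|^2-W}_2\lesssim1,\\
\norm{\nabla B}_{L^2+L^\infty}\lesssim1,\qquad\norm{\Delta B}_{L^2+L^\infty}+\norm{\partial_tB}_{L^2+L^\infty}\lesssim N .
\end{gathered}
\end{equation}
Indeed, $|z|\le2|a_L|+|q_L|^{1/2}$ implies $\norm{z^\flat}_\infty\lesssim A+N^{d/4}\lesssim A$. The bounds on spatial derivatives follow from this, \eqref{basic} and Bernstein's inequality. The third bound follows from
$$
|B|^2-W=q_L-2\re(\bar B\zeta)-|\zeta|^2 .
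$$
To bound $\partial_tz^\flat$, apply $P_{\le N/64}$ to \eqref{trunc}. We have $|G(a_L+z)|\lesssim A|q_L|+|q_L|^{3/2}$, and $|q_L|^{3/2}$ is bounded in $L^{4/3}$. This term therefore contributes $O(A+N^{d/4})$ in $L^2$. All the other terms contribute $O(N)$ by \eqref{basic}. This proves \eqref{Bbounds}.

\medskip\noindent\textbf{Linearization.}
Call $F$ an \emph{error} if, for all $t\in J$ and all $k$,
$$
\norm{F(t)}_{L^2+L^{4/3}}\le C\norm{\zeta(t)}_{L^2\cap L^4}+C\eta+C_kN^{-k}.
$$
We write $\equiv$ for equality up to an error. We shall repeatedly use H\"older's inequality in the form
\begin{equation}\label{holder}
\norm{f_1f}_{L^2+L^{4/3}}\le\norm{f_1}_{L^2+L^\infty}\norm{f}_{L^2\cap L^4}.
\end{equation}
Let $k_N(y)=N^d\langle Ny\rangle^{-d-3}$. Since $|B(x)-B(x-y)|\le|y|\int_0^1|\nabla B(x-sy)|\,ds$, inequalities \eqref{Bbounds} and \eqref{holder} give
\begin{equation}\label{comm}
\Big\|N\int k_N(y)\,|B(x)-B(x-y)|\,|f(x-y)|\,dy\Big\|_{L^2+L^{4/3}}\lesssim\norm{f}_{L^2\cap L^4}.
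\end{equation}

Put $w=P_Nz=P_N\zeta$. We show that
\begin{equation}\label{weq}
i\D_Lw\equiv\big(-\tfrac12\Delta+|B|^2\big)w+B^2\bar w .
\end{equation}
First expand
$$
G(B+\zeta)=G(B)+|B|^2\zeta+B^2\bar\zeta+O\Big(\big(\big||B|^2-W\big|+|B||\zeta|+|\zeta|^2\big)|\zeta|\Big).
$$
The coefficient of $|\zeta|$ in the last term is bounded in $L^2$, so this term is an error.

The functions $G(B)$, $\theta z^\flat$, $v_L\cdot\nabla z^\flat$ and $(\dv v_L)z^\flat$ are finite sums of products $f\Pi$ of the following kind. The factor $\Pi$ has Fourier support in $|\xi|\le3N/32$ and satisfies $\norm{\Pi}_2\lesssim A^3$. The derivatives of $f$ of order at least two are uniformly bounded. Hence $P_N(\Pi\,P_{\le N/16}f)=0$, and $\norm{f-P_{\le N/16}f}_\infty\le C_kN^{-k}$ for every $k$. Thus $P_N$ maps these four functions to errors. The functions $P_Nr$, $P_Ng$ and $P_N(\theta\zeta)$ are errors as well.

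The commutators $[P_N,|B|^2]\zeta$ and $[P_N,B^2]\bar\zeta$ are errors by \eqref{comm}. Finally, an integration by parts in its kernel shows that $[P_N,\D_L]$ has norm $O(\norm{\nabla v_L}_\infty)$ on $L^2$. Applying $P_N$ to \eqref{trunc} therefore gives \eqref{weq}.

\medskip\noindent\textbf{Diagonalization.}
For a function $F(b,\xi)$ on $\mathbb C\times\R^d$, put
$$
T_Ff(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}F(B(t,x),\xi)\hat f(\xi)\,d\xi=\int K_F(B(t,x),y)f(x-y)\,dy .
$$
We say that $F$ has order $j$ if $F(b,\xi)=N^jF_0(b/N,\xi/N)$, where $F_0$ is a fixed smooth function on $\R^2\times\R^d$ that vanishes for large $|\xi|$. In that case
$$
|\partial_b^\alpha K_F(b,y)|\lesssim N^{j-|\alpha|}k_N(y)\quad\text{for }|b|\lesssim N .
$$
If the orders of $F$ and $H$ add up to $2$, it follows that
$$
|(T_FT_H-T_{FH})f(x)|\lesssim N\int k_N(y)|B(x)-B(x-y)|\,(k_N*|f|)(x-y)\,dy .
$$
By \eqref{comm}, we obtain
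\begin{equation}\label{product}
T_FT_Hf\equiv T_{FH}f\quad\text{for }f=w,\bar w .
\end{equation}
The same argument gives \eqref{product} when $F$ has order $0$ and $H$ is $|b|^2$ or $\bar b^2$.

Choose a real $\psi\in C_0^\infty(\R^d\setminus0)$ with $\psi=1$ for $1/4\le|\xi|\le4$. Put $\epsilon=|\xi|^2/2$ and $\omega=(\epsilon^2+2\epsilon|b|^2)^{1/2}$, and define
$$
c=\frac{\psi(\xi/N)\,b^2}{\epsilon+|b|^2+\omega},\qquad\lambda=\psi(\xi/N)(\omega-\epsilon).
$$
These functions have orders $0$ and $2$ respectively. Since $(\epsilon+|b|^2)^2-\omega^2=|b|^4$, on the Fourier supports of $w$ and $\bar w$ we have
\begin{equation}\label{algebra}
\epsilon+|b|^2-c\bar b^2=\epsilon+\lambda,\qquad b^2-c(\epsilon+|b|^2)=c(\epsilon+\lambda).
\end{equation}

Set $Z=w+T_c\bar w$. We have $|K_c(B,y)|\lesssim(A/N)^2k_N(y)$. Hence, if $N_0$ is large,
\begin{equation}\label{equiv}
\tfrac12\norm{w}_j\le\norm{Z}_j\le2\norm{w}_j\quad\text{for }j=2,4 .
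\end{equation}
Differentiation under the integral sign gives
\begin{align*}
|[\Delta,T_c]\bar w|&\lesssim\frac{|\nabla B|}{N}\,k_N*|\nabla w|+\Big(\frac{|\Delta B|}{N}+\frac{|\nabla B|^2}{N^2}\Big)k_N*|w|,\\
|[\D_L,T_c]\bar w|&\lesssim\Big(1+\frac{|\partial_tB|+A|\nabla B|}{N}\Big)k_N*|w|+(|y|k_N)*|\nabla w| .
\end{align*}
Both are errors, by \eqref{Bbounds}, \eqref{holder} and $\norm{\nabla w}_{L^2\cap L^4}\lesssim N\norm{\zeta}_{L^2\cap L^4}$. The operator $\D_L$ has real coefficients, and $T_c$ maps errors to errors. Using \eqref{weq}, its complex conjugate, \eqref{product} and \eqref{algebra}, we find
\begin{align*}
i\D_LZ&\equiv\big(-\tfrac12\Delta+|B|^2\big)w+B^2\bar w-T_c\Big(\big(-\tfrac12\Delta+|B|^2\big)\bar w+\bar B^2w\Big)\\
&\equiv T_{\epsilon+\lambda}w+T_{c(\epsilon+\lambda)}\bar w\equiv\big(-\tfrac12\Delta+T_\lambda\big)Z .
\end{align*}

\medskip\noindent\textbf{Passage to a smooth Hamiltonian.}
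The function $\lambda$ depends on $b$ only through $s=|b|^2$. More precisely,
$$
\lambda=s\,\lambda_0(s/N^2,\xi/N),\qquad\lambda_0(s,\xi)=\frac{2\epsilon\,\psi(\xi)}{\epsilon+(\epsilon^2+2\epsilon s)^{1/2}},
$$
and $\lambda_0$ is smooth for $s\ge0$. Write $K_\lambda(b,y)=K(|b|^2,y)$. For $0\le s\lesssim N^2$ we have
$$
|K(s,y)|\lesssim s\,k_N(y),\qquad|\partial_sK(s,y)|\lesssim k_N(y).
$$
Since $\norm{\,|B|^2-W}_2\lesssim1$, replacing $|B|^2$ by $W$ in $T_\lambda Z$ produces an error.

Now put $Y=e^{i\varphi_L}Z$. After this replacement and conjugation, $T_\lambda$ becomes the operator with kernel
$$
K(W(x),x-y)\,e^{i(\varphi_L(x)-\varphi_L(y))}.
$$
We compare it with the Weyl quantization of $h_1=W\lambda_0(W/N^2,(\xi-v_L)/N)$, whose kernel is
$$
K\big(W(\tfrac{x+y}2),x-y\big)\,e^{i(x-y)\cdot v_L(\frac{x+y}2)}.
$$
Because $|\nabla W|\lesssim A$ and $|\nabla v_L|\lesssim1$, the two kernels differ by
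$$
O\big((A|x-y|+A^2|x-y|^2)\,k_N(x-y)\big).
$$
The difference of the operators is thus uniformly bounded on $L^2$. Consequently
$$
i\partial_tY\equiv\big(-\tfrac12\Delta+h^w\big)Y,\qquad h=h_1-\partial_t\varphi_L-\tfrac12|v_L|^2 .
$$

The symbol $h$ is real and supported in $|x|\le2L$. There we have
$$
|\partial_x^\alpha(W/N^2)|+|\partial_x^\alpha(v_L/N)|\lesssim\jx^{-\beta|\alpha|}.
$$
The chain rule then gives $|\partial_x^\alpha\partial_\xi^\mu h|\lesssim\jx^{\beta(2-|\alpha|)}N^{-|\mu|}$, which implies \eqref{hbound}. We enlarge $N_0$ so that $A\le\tau_0N$, and apply Proposition \ref{strichartz}. Since $|J|\le1$ and $1/p'-1/p=1-d/4\ge1/4$, every error $F$ satisfies
$$
\norm{F}_{L^1(J;L^2)+L^{p'}(J;L^{4/3})}\le C|J|^{1/4}\norm{\zeta}_{L^p(J;L^2\cap L^4)}+C\eta+C_kN^{-k}.
$$
Together with \eqref{equiv} and $\zeta=\sum_{N'>N/64}P_{N'}z$, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main} (i)}\label{proof1}
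We first combine the estimates of Sections \ref{energy} and \ref{high}.

\begin{proof}[Proof of Proposition \ref{apriori}]
Fix an integer $m$ with $\delta(m-3)\ge5$. Put
$$
M(J)=\sup_{N\ge2}N^{m+2}s_N(J),\qquad M_0(t)=\sup_{N\ge2}N^{m+2}\norm{P_Nz(t)}_2 .
$$
These quantities are finite because $z\in\Sch([0,T'])$. For $t\in J$ we have $M_0(t)\le M(J)$ and $\norm{\nabla z(t)}_{H^m}\le C_m(1+M(J))$. By the choice of $m$,
$$
\eta_N(J)\le C_mL^{3-m}\sup_JE_m^{1/2}\le C_mN^{-m-2}\sup_JE_m^{1/2}.
$$
Use Proposition \ref{key} with $k=m+2$ for $N\ge N_0$, and the bound $s_N(J)\lesssim1$ for $N<N_0$. Together with \eqref{Em}, this gives
\begin{align*}
M(J)&\le C_m\Big(1+M_0(t_0)+\sup_JE_m^{1/2}+|J|^{1/4}M(J)\Big),\\
\sup_JE_m&\le E_m(t_0)+C_m|J|\Big(1+\sup_JE_m+M(J)^2\Big).
\end{align*}
Hence there is $\tau_m>0$, independent of $z$ and $t_0$, such that $|J|\le\tau_m$ implies
$$
M(J)^2+\sup_JE_m\le C_m'\big(1+M_0(t_0)^2+E_m(t_0)\big).
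$$
After at most $1+T/\tau_m$ iterations we obtain bounds for $E_m$ and $\norm{\nabla z}_{H^m}$ on $[0,T']$. Since $m$ can be taken arbitrarily large, these bounds control every Schwartz seminorm.
\end{proof}

The transformation $(a,\varphi,z)(t)\mapsto(\bar a,-\varphi,\bar z)(-t)$ preserves backgrounds and \eqref{zeq}. All our estimates therefore hold for negative times too. Fix $I=[-T,T]$.

\medskip\noindent\textbf{Existence.}
Multiply $a_0$, $\varphi_0$ and $V$ by $\chi(x/n)$. The resulting triples are compactly supported and form a bounded set. Let $(a^n,\varphi^n)$ be the backgrounds given by Lemma \ref{formal}.

We use the classical local theory for \eqref{NLS} (see \cite{Cazenave}). For $V\in C_0^\infty$ and $u_0\in\Sch$ there is a unique local solution, smooth in time with values in $\Sch$, and it continues as long as its $L^\infty$ norm stays bounded. Let $u^n$ be this solution for the $n$-th triple. The function $z^n=e^{-i\varphi^n}u^n-a^n$ satisfies the hypotheses of Proposition \ref{apriori}. Hence $u^n$ stays bounded and exists on all of $I$. By \eqref{zeq}, the time derivatives of $z^n$ are also bounded in $\Sch$, uniformly in $n$.

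Thus $(a^n+z^n,\varphi^n)$ is bounded in $S^\beta(I)\times S^{2\beta}(I)$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^\infty_{\rm loc}$ to a pair $(b,\varphi)$ with the same bounds. Then $u=e^{i\varphi}b$ solves \eqref{NLS}, and it satisfies \eqref{class} with $\gamma=\beta$.

The pair $(b,\varphi)$ is itself a background. Its function $\theta$ is the limit of $\theta^n+q^n$, which is bounded in $\Sch(I)$, and its function $r$ vanishes by \eqref{beq}.

\medskip\noindent\textbf{Uniqueness.}
Let $\tilde u\in\X(I)$ be another solution and put $z=e^{-i\varphi}\tilde u-b$. Then $z$ solves \eqref{zeq} for the background $(b,\varphi)$, with $r=0$ and $z(0)=0$. It satisfies \eqref{class} for some $\gamma\in[\beta,1)$. Lemma \ref{local} gives
\begin{equation}\label{uniq}
|\partial_te+\dv\mathbf j|\lesssim e,\qquad|\mathbf j|\lesssim\jx^\gamma e+|\nabla z||\Delta z| .
\end{equation}
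Suppose that, for some $\sigma\in\R$,
\begin{equation}\label{decay}
\sup_{t\in I}\int_{R\le|x|\le2R}e\,dx\lesssim R^\sigma\quad\text{for }R\ge1 .
\end{equation}
This holds for large $\sigma$ by \eqref{class}. Put $\gamma'=(1+\gamma)/2$ and $\Omega=\{R/2<|x|<4R\}$, where $R\ge2$. For $n$ large enough, depending on $\sigma$, interpolation gives
$$
\norm{\Delta z}_{L^2(\Omega)}\lesssim\norm{\nabla z}_{L^2(\Omega)}^{1-\frac1n}\norm{\nabla z}_{H^n(\Omega)}^{\frac1n}\lesssim R^{\frac\sigma2(1-\frac1n)+\frac{\gamma(n+2)+d/2}{n}}\le R^{\frac\sigma2+\gamma'}.
$$
Therefore $\int_\Omega|\mathbf j|\,dx\lesssim R^{\sigma+\gamma'}$.

Test \eqref{uniq} against $\chi(x/2R)-\chi(2x/R)$, whose gradient is $O(1/R)$ and is supported in $\overline\Omega$. Since $e(0)=0$, Gronwall's lemma gives \eqref{decay} with $\sigma$ replaced by $\sigma-(1-\gamma')$. By iteration, \eqref{decay} holds for every $\sigma$, and so $\int_\Omega|\mathbf j|\,dx\to0$ as $R\to\infty$. Finally, test \eqref{uniq} against $\chi(x/R)$, apply Gronwall's lemma and let $R\to\infty$. We obtain $e=0$, that is, $\tilde u=u$.

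In particular, the solutions constructed for different $T$ agree, and they define a global solution.

\medskip\noindent\textbf{Continuous dependence.}
The bounds on $(b,\varphi)$ are uniform on bounded sets of data. For a sequence of data as in the theorem, every subsequence of solutions therefore has a further subsequence converging in $C^\infty_{\rm loc}(I\times\R^d)$. Its limit lies in $\X(I)$ and solves the limiting problem. Uniqueness shows that the whole sequence converges. \qed

\section{Proof of Theorem \ref{main} (ii)}\label{proof2}
We use the virial identity (see \cite{Glassey}) with a compactly supported weight, as in the test function method of Mitidieri--Pohozaev \cite{MP}. Let $\beta\ge1$ and $R\ge4$. Let $u$ be a smooth radial solution on $[0,T]\times\R^d$ with $u(0,x)=\jx^\beta$ for $|x|\le R$. Assume that
\begin{equation}\label{small}
\sup_{0\le t\le T}\int_{|x|\le1}\big(|\nabla u|^2+|u|^4\big)\,dx\le R^2 .
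\end{equation}
We shall prove that
\begin{equation}\label{life}
T\le C_\beta R^{1-\beta}\quad\text{if }R\ge R_\beta,
\end{equation}
where $C_\beta$ and $R_\beta$ depend only on $\beta$. Both assertions then follow with $T_0=2C_1$. Indeed, a fixed smooth solution satisfies \eqref{small} for all large $R$, and for the radial solutions $u_n$ we take $R=n$.

Let $f(s)=s^{-1}(1-s)_+^8$ and
$$
\Psi(x)=R\chi(2x)+(1-\chi(2x))f(|x|/R).
$$
Then $\Psi\in C^4$ is non-negative and supported in $|x|\le R$, and $\Psi\ge2^{-7}$ for $|x|\le R/2$. Its $C^4$ norm on the unit ball is $O(R)$. The function $f$ is convex and non-increasing, and $f''+2f'/s=56s^{-1}(1-s)_+^6$. Since $d\le3$, for $|x|\ge1$ and $s=|x|/R$ we have
$$
\Delta\Psi\ge\Theta:=56R^{-2}s^{-1}(1-s)_+^6,\qquad|\Delta^2\Psi|\lesssim R^{-4}s^{-5}(1-s)_+^4 .
$$
Since $d\ge2$, it follows that
\begin{equation}\label{ints}
\int_{1<|x|<R}\frac{\Psi^2}{\Theta}\,dx\lesssim R^{d+2},\qquad\int_{1<|x|<R}\frac{|\Delta^2\Psi|^2}{\Theta}\,dx\lesssim R^3 .
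\end{equation}

Put $F(t)=\int\Psi|u|^2dx$. The local conservation laws for mass and momentum give
$$
F''=\int\Big(\sum_{j,k}\partial_j\partial_k\Psi\,\re(\partial_j\bar u\,\partial_ku)+\tfrac12|u|^4\Delta\Psi-\tfrac14|u|^2\Delta^2\Psi\Big)dx .
$$
By \eqref{small}, the unit ball contributes $O(R^3)$. Outside it the first term is non-negative, because $u$ is radial and $f''\ge0$. By Young's inequality and the second bound in \eqref{ints},
$$
F''\ge\frac14\int_{|x|>1}|u|^4\Theta\,dx-CR^3 .
$$
The unit ball contributes $O(R^2)$ to $F$. The Cauchy--Schwarz inequality and the first bound in \eqref{ints} therefore give
$$
F^2\lesssim R^4+R^{d+2}\int_{|x|>1}|u|^4\Theta\,dx .
$$
Hence, for an absolute constant $c_0>0$,
$$
F''\ge2c_0R^{-d-2}F^2-CR^3 .
$$

The initial datum is real on the support of $\Psi$, so $F'(0)=0$. Also $F(0)\ge c_\beta R^{d+2\beta}$, which gives $R^{-d-2}F(0)^2\ge c_\beta^2R^4$. For $R\ge R_\beta$, a continuity argument now shows that $F$ is non-decreasing and
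$$
F''\ge c_0R^{-d-2}F^2\quad\text{on }[0,T].
$$
Multiplying by $F'$ and integrating, we get $(F')^2\ge\frac23c_0R^{-d-2}(F^3-F(0)^3)$. Consequently
$$
T\lesssim\big(R^{-d-2}F(0)\big)^{-1/2}\int_1^\infty\frac{ds}{\sqrt{s^3-1}},
$$
which proves \eqref{life}. \qed

\appendix
\section{Proof of Proposition \ref{strichartz}}\label{app}
When $h$ is a potential, the dispersive estimate below is due to Fujiwara \cite{Fujiwara}. We follow the wave packet method of Koch--Tataru \cite{KT}, and give the argument in order to check uniformity in $A$ and $N$.

By the Calder\'on--Vaillancourt theorem, the $L^2$ operator norm of a Weyl quantization is controlled by the supremum norms of finitely many derivatives of its symbol. Thus $h^w$ is self-adjoint with norm $O(A^2)$. The Dyson series defines a unitary propagator $U(t,s)$ for $-\frac12\Delta+h^w$. It preserves $\Sch$, since $h$ is bounded with all its derivatives.

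\begin{lemma}\label{disp}
If $\tau_0$ is small enough, then $\norm{U(t,s)}_{L^1\to L^\infty}\lesssim|t-s|^{-d/2}$ for $N^{-2}\le|t-s|\le\tau_0$.
\end{lemma}

\begin{proof}
By taking adjoints, we may assume that $\tau=t-s>0$. After the dilation $x\mapsto\tau^{1/2}x$, it suffices to bound $\widetilde U(1):L^1\to L^\infty$ uniformly. Here $\widetilde U(\sigma)$ is the propagator for the symbol
$$
H(\sigma,x,\xi)=\tfrac12|\xi|^2+\tilde h,\qquad\tilde h=\tau h(s+\tau\sigma,\tau^{1/2}x,\tau^{-1/2}\xi),\qquad0\le\sigma\le1 .
$$
Since $\tau N^2\ge1$, assumption \eqref{hbound} gives, for $|\alpha|+|\mu|\ge2$,
\begin{equation}\label{scaled}
|\partial_x^\alpha\partial_\xi^\mu\tilde h|\le C_{\alpha\mu}\max\{\tau^2,\tau A/N,A^2/N^2\}\le C_{\alpha\mu}\tau_0^2 .
\end{equation}
The three entries correspond to $|\alpha|\ge2$, $|\alpha|=1$ and $\alpha=0$.

Let $X_\sigma=(x_\sigma,\xi_\sigma)$ be the Hamilton flow of $H$, starting from $X_0=(x_0,\xi_0)$. The variational equations and \eqref{scaled} give $\partial x_1/\partial\xi_0={\rm Id}+O(\tau_0^2)$. For small $\tau_0$, the map $\xi_0\mapsto x_1$ is therefore a diffeomorphism of $\R^d$ with Jacobian at least $1/2$.

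Put $\pi(X_0)=e^{i(\xi_0\cdot x-x_0\cdot D_x)}$, and let $g_0$ be a Gaussian with $\norm{g_0}_2=1$. The identity $\pi(X)^*H^w\pi(X)=H(X+\cdot)^w$ and Hamilton's equations show that
$$
\widetilde U(\sigma)\pi(X_0)g_0=e^{i\vartheta_\sigma}\pi(X_\sigma)g_\sigma .
$$
Here $\vartheta_\sigma$ is real, and $i\partial_\sigma g_\sigma=Q_\sigma^wg_\sigma$ with
$$
Q_\sigma(X)=H(\sigma,X_\sigma+X)-H(\sigma,X_\sigma)-X\cdot\nabla_XH(\sigma,X_\sigma).
$$

The derivatives of $Q_\sigma$ of order at least two are uniformly bounded, and $\nabla Q_\sigma(0)=0$. By Taylor's formula and the Calder\'on--Vaillancourt theorem, the quantization of a first derivative of $Q_\sigma$ is a sum of uniformly bounded operators composed on the right with $1$, $x_j$ or $D_{x_j}$. Commutation with $x_j$ or $D_{x_j}$ differentiates a Weyl symbol once. Therefore
$$
\norm{[x^\alpha D_x^\mu,Q_\sigma^w]g}_2\lesssim\sum_{|\alpha'|+|\mu'|\le|\alpha|+|\mu|}\norm{x^{\alpha'}D_x^{\mu'}g}_2 .
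$$
Since $Q_\sigma^w$ is symmetric, Gronwall's lemma shows that $g_\sigma$ is bounded in $\Sch$, uniformly in $X_0$ and $0\le\sigma\le1$.

Now insert the resolution of the identity
$$
f=(2\pi)^{-d}\int\langle f,\pi(X_0)g_0\rangle\,\pi(X_0)g_0\,dX_0 .
$$
It shows that the kernel of $\widetilde U(1)$ is bounded by a constant times
$$
\iint\langle x-x_1(x_0,\xi_0)\rangle^{-d-1}\langle y-x_0\rangle^{-d-1}\,d\xi_0\,dx_0\lesssim1 .
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strichartz}]
For $h=0$, the proposition is the usual Strichartz estimate for the admissible pairs $(\infty,2)$ and $(p,4)$; see \cite{Cazenave}.

First suppose that $|J|\le2N^{-2}$. Then
$$
\norm{h^wY}_{L^1L^2}\lesssim\norm{Y}_{L^\infty L^2}.
$$
Unitarity and the free estimate give $\norm{U(t,t_0)f}_{L^pL^4}\lesssim\norm{f}_2$. By duality, the Duhamel integral of $F\in L^{p'}L^{4/3}$ is bounded in $L^\infty L^2$. A second use of the free estimate bounds it in $L^pL^4$. The same holds backwards in time.

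In general, divide $J$ into consecutive intervals $J_l$ of length $N^{-2}$, the last one possibly shorter. Consider the operators
$$
\Gamma_\pm F(t)=\int_{s\in J,\ \pm(t-s)>0}U(t,s)F(s)\,ds .
$$
By the previous paragraph, the blocks $1_{J_l}\Gamma_\pm1_{J_{l'}}$ with $|l-l'|\le1$ are uniformly bounded from $L^{p'}L^{4/3}$ to $L^pL^4$. So is their sum, because $\ell^{p'}\subset\ell^p$.

In the other blocks we have $|t-s|\ge N^{-2}$. There, Lemma \ref{disp} and interpolation with unitarity give
$$
\norm{U(t,s)}_{L^{4/3}\to L^4}\lesssim|t-s|^{-d/4}.
$$
Since $1/p'-1/p=1-d/4$, their sum is bounded by the Hardy--Littlewood--Sobolev inequality. Thus $\Gamma_\pm:L^{p'}L^{4/3}\to L^pL^4$ are uniformly bounded.

Finally, $\Gamma_++\Gamma_-=\mathcal T\mathcal T^*$, where $\mathcal Tf(t)=U(t,t_0)f$. Hence $\mathcal T:L^2\to L^pL^4$ is bounded. The remaining estimates follow by duality and Minkowski's inequality.
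\end{proof}

\end{document}
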